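\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=black, citecolor=black, urlcolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{defn}[equation]{Definition}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\rank}{rank}
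\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\cha}{char}
\newcommand{\kk}{\Bbbk}
\newcommand{\oo}{\otimes}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\bb}{\mathbb}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\git}{/\!\!/}

\begin{document}

\title[Base change and singularities of moduli spaces]{Base change and singularities of moduli spaces of Higgs bundles and sheaves in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C\to T$ be a family of smooth projective curves of genus at least two over a Noetherian scheme. The moduli spaces of semistable Higgs bundles and connections on $C$ are quotients by a general linear group, and outside characteristic zero their construction only ensures compatibility with flat base change. We prove that they commute with arbitrary base change and have normal Gorenstein fibers, for all ranks, degrees and residue characteristics. It follows that the Hitchin morphism is flat in every characteristic. For sheaves on surfaces, we prove base change whenever the determinant is unobstructed and the dimension is the expected one. We also obtain the normal and Gorenstein properties for the singular moduli spaces on generically polarized K3 and abelian surfaces, for Mukai vectors of positive square.
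\end{abstract}

\maketitle

\section{Introduction}

Moduli spaces of semistable sheaves, Higgs bundles and connections exist over any Noetherian base \cite{La1, La3}. They are constructed by taking invariants under $\GL_N$, which is not an exact operation in positive characteristic. This leaves two basic questions open. First, is a fiber of the relative moduli space the moduli space of the corresponding fiber? Second, is the moduli space Cohen--Macaulay? Neither property holds for rings of invariants in general. The first question arises in any comparison of a complex moduli space with its reduction modulo $p$, and in the degeneration of connections to Higgs bundles that underlies non-abelian Hodge theory in characteristic $p$ \cite{dCZ1, dCZ2}. The second governs the flatness of the Hitchin fibration. This paper answers both questions for Higgs bundles and connections on curves of genus at least two, and for large classes of sheaves on surfaces.

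\bigskip

Let $T$ be a Noetherian scheme, and let $C\to T$ be a smooth projective family of geometrically connected curves of genus $g\geq 2$. Fix integers $n\geq 1$ and $d$, and a function $\tau\in \Gamma(T,\mc O_T)$. A \emph{$\tau$-connection} on a vector bundle $E$ is an $\mc O_T$-linear map
\[
\nabla: E\to E\oo \omega_{C/T}, \qquad \nabla(fs)=f\,\nabla(s)+\tau\, s\oo \mathrm{d}f .
\]
We write $M(C/T,\tau)$ for the moduli space of semistable $\tau$-connections of rank $n$ and degree $d$. The choices $\tau=0$ and $\tau=1$ give the Dolbeault space $M_{\rm Dol}$ of Higgs bundles and the de Rham space $M_{\rm dR}$. Replacing $T$ by $\bb A^1_T$ and taking the coordinate for $\tau$ gives the Hodge space $M_{\rm Hod}$. We assume that
\begin{equation}\label{eq:taud}
d\cdot \tau=0 \quad \mbox{in } \Gamma(T,\mc O_T).
\end{equation}
No generality is lost, since the first Chern class shows that the moduli problem lives over the closed subscheme defined by (\ref{eq:taud}).

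\begin{theorem}\label{thm:curves}
The scheme $M(C/T,\tau)$ is flat over $T$, and for every morphism $T'\to T$ of Noetherian schemes the natural map
\[
M(C_{T'}/T',\tau)\longrightarrow M(C/T,\tau)\times_T T'
\]
is an isomorphism. The geometric fibers are normal and Gorenstein, of pure dimension $2n^2(g-1)+2$.
\end{theorem}

In particular, for a curve over a field of characteristic $p$, the scheme-theoretic fiber of $M_{\rm Hod}\to \bb A^1$ over $0$ is $M_{\rm Dol}$.

\begin{corollary}\label{cor:hitchin}
The Hitchin morphism of $M_{\rm Dol}$ is flat, over any base and for all $n$ and $d$. For a curve over an algebraically closed field whose characteristic $p>0$ divides $d$, the Hodge--Hitchin and de Rham--Hitchin morphisms, defined by the $p$-curvature, are flat as well.
\end{corollary}

Now let $S\to T$ be a polarized smooth projective family of geometrically connected surfaces, and let $\Pi\subset \Pic_{S/T}$ be an open subscheme that is smooth over $T$. Denote by $\mc M$ the stack of Gieseker semistable sheaves with a fixed Hilbert polynomial and with determinant in $\Pi$, and by $M$ its moduli space. We say that $\mc M$ has the \emph{expected dimension} if, at every polystable sheaf $E$ on a geometric fiber, the corresponding fiber of $\mc M$ has dimension
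\begin{equation}\label{eq:expdim}
\dim \Ext^1(E,E)-\dim \Hom(E,E)-\dim \Ext^2(E,E)_0 .
\end{equation}
Here the subscript $0$ indicates the kernel of the trace.

\begin{theorem}\label{thm:surfaces}
With the notation above, the following hold.
\begin{enumerate}
\item If $\mc M$ has the expected dimension, then $M$ is flat over $T$ and its formation commutes with arbitrary base change.
\item Assume that the geometric fibers of $S$ have trivial canonical bundle. Assume also that $\chi(E_i,E_j)\leq -2$ for all stable summands $E_i,E_j$ (possibly equal) of every polystable sheaf $E$ in $\mc M$. Then $\mc M$ has the expected dimension, and the geometric fibers of $M$ are normal and Gorenstein, of dimension $2-\chi(E,E)$ at $E$.
\end{enumerate}
\end{theorem}

For results establishing the expected dimension when the discriminant is large, see \cite[Chapter 9]{HL} and \cite{La2}. Part (2) applies to families of K3 or abelian surfaces, with $\Pi=\mc L\cdot \Pic^0_{S/T}$ for a line bundle $\mc L$ on $S$, if the Mukai vector $v$ satisfies $v^2>0$ and the polarization is $v$-generic on all geometric fibers. Indeed, the Mukai vectors of the $E_i$ are then positive multiples of $v$, and they have even square. Thus the singular symplectic moduli spaces of \cite{KLS}, including those of O'Grady, are covered in every characteristic.

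\medskip

In characteristic zero base change is automatic, and the singularities have been studied in \cite{Si, CB2, KLS}, among other places. Spreading out extends such results to characteristics beyond an ineffective bound. When $n$ and $d$ are coprime there are no strictly semistable objects, and the spaces in Theorem \ref{thm:curves} are smooth and compatible with base change (see \cite{dCZ2} and \cite[Section 5.3]{dCF}). For vector bundles on curves, where the moduli stack is smooth, specialization and singularities were treated by Venkata Balaji and Mehta \cite{VM} with the help of good filtrations and Hashimoto's theorem \cite{Ha}. In the non-coprime case, which includes degree zero, the stack of Higgs bundles is singular. There the map from $M_{\rm Dol}$ to the zero fiber of $M_{\rm Hod}$ was known to be bijective \cite[Section 2.2]{dCZ1}. To our knowledge, it was not known in arbitrary characteristic to be an isomorphism, nor was $M_{\rm Dol}$ known to be Cohen--Macaulay.

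\medskip

The singularities are controlled by moment maps of quivers. We state the one-vertex case here, and refer to Proposition \ref{prop:shell} and Theorem \ref{thm:quiver} for the general one.

\begin{theorem}\label{thm:comm}
Let $g\geq 2$, and let $Z$ be the scheme of $2g$-tuples of $n\times n$ matrices with $\sum_{i=1}^g [x_i,y_i]=0$, over an algebraically closed field of characteristic $p>0$. Then $Z$ is a strongly $F$-regular complete intersection, and $Z\git\GL_n$ is normal and Gorenstein.
\end{theorem}

The first assertion is a counterpart, for every prime, of the theorems on rational singularities of Aizenbud--Avni \cite{AA}, Budur \cite{Bu} and Vernet \cite{Ve}. The second needs a separate argument, as there is no Reynolds operator.

\smallskip

\textbf{Outline of the proofs.}
At a polystable object, the tangent and obstruction spaces are modules over the automorphism group whose coordinate rings have good filtrations. We pull back a finite equivariant resolution along a map of Rees algebras, and deduce that the higher $\GL_N$-cohomology of the parameter scheme vanishes. This gives base change. Similar vanishing provides a flat degeneration of the moduli space to the quotient of a normal cone, and in the symplectic cases this quotient is an affine quiver variety. To prove that it is Gorenstein, we show by a weight estimate on the nullcone that the obstruction vanishes in half of the degrees, and obtain the other half from duality.

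\section{Preliminaries}

We let $\kk$ be an algebraically closed field of any characteristic. Schemes over $\kk$ are of finite type, reductive groups are smooth and connected, and modules over algebraic groups are rational.

Let $L$ be a reductive group over $\kk$. A \emph{good filtration} of an $L$-module is an exhaustive ascending filtration whose quotients are dual Weyl modules. A module $N$ with a good filtration satisfies $H^i(L,N)=0$ for $i>0$. Such modules are closed under tensor products and under cokernels of injective maps \cite[II.4.13, II.4.17, II.4.21]{Ja}. A finite-dimensional module $W$ is called \emph{good} if $\kk[W]=\Sym W^*$ has a good filtration.

\begin{lemma}\label{lem:good}
Let $L=\prod_{i=1}^r \GL(V_i)$, and let $W$ be a finite direct sum of modules $\Hom(V_i,V_j)$. Then $W$ is good, and so is the kernel of any $L$-map from $W$ to a trivial module.
\end{lemma}

\begin{proof}
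The first claim follows from the Cauchy filtration and the closure under tensor products. If $W$ is good and $W_0$ is the kernel of a non-zero invariant linear form, then $\kk[W_0]$ is the cokernel of an injective $L$-map $\kk[W]\to \kk[W]$. The second claim follows by induction.
\end{proof}

\begin{lemma}\label{lem:wedge}
If $W$ is good and $N$ has a good filtration, then $H^i(L,\,N\oo \bigwedge^j W^*)=0$ for $i>j$.
\end{lemma}

\begin{proof}
The case $j=0$ is clear. For $j>0$, tensor the exact Koszul complex
\[
0\to \textstyle\bigwedge^j W^*\to \bigwedge^{j-1}W^*\oo \Sym^1 W^*\to \dots \to \Sym^j W^*\to 0
\]
with $N$. It suffices that $H^{i-l+1}(L,\,N\oo \Sym^l W^*\oo \bigwedge^{j-l}W^*)=0$ for $1\leq l\leq j$, and this holds by induction on $j$.
\end{proof}

We rely on the following finiteness theorem \cite{FvdK, vdK}. The statement for a module $N$ follows from the one for algebras, applied to the square-zero extension $B\oplus N$.

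\begin{theorem}\label{thm:vdk}
Let $G$ be a reductive group scheme over a Noetherian ring $\Lambda$, acting on a finitely generated $\Lambda$-algebra $B$. Let $N$ be a finitely generated $B$-module with a compatible $G$-action. Then $B^G$ is a finitely generated $\Lambda$-algebra, and each $H^i(G,N)$ is a finitely generated $B^G$-module.
\end{theorem}

Next we fix notation for obstructions. For a closed point $x$ of a $\kk$-scheme $X$, write $\widehat{\mc O}_{X,x}=\kk[[T_x^*X]]/\mf a$, and let $\mf n$ be the maximal ideal of the power series ring. We put
\[
\Ob_x=(\mf a/\mf n\mf a)^*, \qquad \kappa_x: T_xX\to \Ob_x ,
\]
where $\kappa_x(v)$ sends an element of $\mf a$ to the value at $v$ of its quadratic part. If $X$ is defined by an ideal $J$ in a smooth scheme, on which $x$ has ideal $\mf m_x$, then
\begin{equation}\label{eq:ob}
\Ob_x^*=\ker\big(J/\mf m_xJ\to \mf m_x/\mf m_x^2\big).
\end{equation}
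Consider small extensions $A'\to A$ of local Artinian $\kk$-algebras, with kernel $\mf i$. An \emph{obstruction theory} with values in a vector space $\mathsf O$ assigns functorially, to each such extension and each $A$-point centered at $x$, a class in $\mathsf O\oo \mf i$ that vanishes exactly when the point lifts to $A'$. Every obstruction theory is induced by a unique injective linear map $\Ob_x\to \mathsf O$ \cite{FM}. This map sends $\kappa_x(v)$ to the obstruction to extending $v$ over $\kk[\epsilon]/(\epsilon^3)$.

There is a standard relative version over a complete Noetherian local ring $\Lambda$ with residue field $\kk$ (cf.\ \cite[Section 2.A]{HL}). An obstruction theory for Artinian $\Lambda$-algebras yields a presentation
\begin{equation}\label{eq:pres}
\widehat{\mc O}_{X,x}=\Lambda[[y_1,\dots,y_m]]/(f_1,\dots,f_e), \qquad e\leq \dim \mathsf O,
\end{equation}
in which $m$ is the dimension of the tangent space of the closed fiber.

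\smallskip

Finally, suppose that $\cha\kk=p>0$. We call an element $h$ of a $\kk$-algebra $B$ \emph{split} if the map $B\to F^e_*B$, $1\mapsto h$, splits for some $e>0$. Split elements are non-zerodivisors, and composing splittings shows that they are closed under products. If $h$ is split and $B[1/h]$ is strongly $F$-regular, then $B$ is strongly $F$-regular \cite[Theorem 3.3]{HH1}.

\begin{lemma}\label{lem:fedder}
Let $f_1,\dots,f_c,h$ be homogeneous polynomials of positive degree. Suppose that, for some monomial order, the monomial $\ini(f_1)\cdots \ini(f_c)$ is squarefree and coprime to $\ini(h)$. Then $f_1,\dots,f_c$ is a regular sequence. If $\cha \kk=p>0$, then $h$ is split in the quotient by $(f_1,\dots,f_c)$.
\end{lemma}

\begin{proof}
The initial monomials form a regular sequence, hence so do the $f_i$. For $q=p^e>\deg h$, all exponents in the initial monomial of $h\,(f_1\cdots f_c)^{q-1}$ are less than $q$. The Fedder--Glassbrenner criterion \cite{Gl} gives the splitting.
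\end{proof}

\section{Normal cones and good filtrations}

Let a reductive group $G$ act on an affine $\kk$-scheme $X$. In this section $x\in X$ is a point whose orbit $O$ is closed and whose scheme-theoretic stabilizer $L$ is reductive. We write $\bar x$ for its image in $X\git G$. The group $L$ acts on $\Ob_x$, on the space
\[
N_x=T_xX/T_xO,
\]
and on the fiber $C_x\subset N_x$ of the normal cone of $O$ in $X$. Since $O=G/L$ is affine, every equivariant $\kk[O]$-module $N$, with fiber $N(x)$, satisfies
\begin{equation}\label{eq:shapiro}
H^i(G,N)=H^i(L,N(x)),
\end{equation}
by \cite[I.4.6, I.5.13]{Ja}. The same holds for bounded complexes.

Good filtrations pass to suitable graded complete intersections \cite{Do}. More generally, L\H{o}rincz \cite[Proposition 3.5]{Lo} shows that they pass to preimages of the expected codimension, by pulling back a finite equivariant resolution. Related arguments for Langlands parameters appear in \cite[Chapter VIII]{FS}. Our schemes come with neither a grading nor an equivariant system of equations, so we apply the pull-back technique to Rees algebras.

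\begin{proposition}\label{prop:acyclic}
Assume that $X$ is a local complete intersection, and that the $L$-modules $N_x$ and $\Ob_x$ are good. Then for $i>0$ the $\kk[X]^G$-module $H^i(G,\kk[X])$ vanishes in a neighborhood of $\bar x$.
\end{proposition}

\begin{proof}
Embed $X$ equivariantly as a closed subscheme of a $G$-module $Y$. Let $J\subset I\subset \kk[Y]$ be the ideals of $X$ and $O$, and consider the graded $G$-algebras
\[
\mc R_J=\kk[Y][t,Jt^{-1}]\ \subset\ \mc R_I=\kk[Y][t,It^{-1}].
\]
Both ideals are locally generated by regular sequences. Hence $\mc R_J/t=\Sym_{\kk[X]}(J/J^2)$ and $\mc R_I/t=\Sym_{\kk[O]}(I/I^2)$.

The $\mc R_J$-module $\kk[X][t]=\mc R_J/(Jt^{-1})$ has finite projective dimension. After inverting $t$ this holds because $Y$ is smooth. At primes containing $t$ it can be checked modulo the non-zerodivisor $t$, where the Koszul complex resolves $\kk[X]$ over $\Sym(J/J^2)$. Resolve $\kk[X][t]$ by modules $\mc R_J\oo V$, with $V$ a finite-dimensional graded $G$-module, and truncate. We get a finite resolution $P_\bullet$ by finitely generated projective modules that are graded and equivariant. Put
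\[
\mc P=P_\bullet\oo_{\mc R_J}\mc R_I .
\]
Then $\mc P[t^{-1}]$ is a resolution of $\kk[X][t,t^{-1}]$.

Consider $\mc P/t$, a complex of equivariant $\kk[O]$-modules. The complex $P_\bullet/t$ resolves $\kk[X]$ and has terms that are flat over $\kk[X]$. Its fiber at $x$ is therefore a projective resolution of $\kk$ over $\Sym(J/\mf m_xJ)$. Let $\phi:J/\mf m_xJ\to I/\mf m_xI$ be the natural map. The $j$th homology of the fiber of $\mc P/t$ at $x$ is then
\[
\Tor_j^{\Sym(J/\mf m_xJ)}\big(\kk,\,\Sym(I/\mf m_xI)\big)=\textstyle\bigwedge^j(\ker\phi)\oo \Sym(\coker\phi).
\]
As $O$ is smooth, $I/\mf m_xI=(T_xY/T_xO)^*\subset \mf m_x/\mf m_x^2$. Thus $\coker\phi=N_x^*$, and $\ker\phi=\Ob_x^*$ by (\ref{eq:ob}). Lemma \ref{lem:wedge}, equation (\ref{eq:shapiro}) and the hypercohomology spectral sequence give $\bb H^i(G,\mc P/t)=0$ for $i>0$.

Fix $i>0$ and set $\mc H=\bb H^i(G,\mc P)$. We have shown that $t\mc H=\mc H$. By Theorem \ref{thm:vdk}, $\mc H$ is a finitely generated graded $\mc R_I^G$-module, so it is killed by an element of $1+t\mc R_I^G$. Its annihilator is homogeneous. Taking the component of degree zero, we find that $\mc H$ is killed by an element of $1+I^G$. This element does not vanish at $\bar x$, and it kills $\mc H[t^{-1}]=H^i(G,\kk[X])[t,t^{-1}]$.
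\end{proof}

Vanishing on the fibers of a family is enough for base change.

\begin{proposition}\label{prop:bc}
Let $G$, $\Lambda$, $B$ be as in Theorem \ref{thm:vdk}, with $B$ flat over $\Lambda$. Assume that $H^1(G,B\oo_\Lambda \kk)=0$ for every geometric point $\Lambda\to\kk$. Then $B^G$ is flat over $\Lambda$, and $B^G\oo_\Lambda N=(B\oo_\Lambda N)^G$ for every $\Lambda$-module $N$.
\end{proposition}

\begin{proof}
We claim that $H^1(G,B\oo N)=0$ for all $N$. By direct limits, prime filtrations and Noetherian induction, we may assume that $N=\Lambda/\mf p$ for a prime $\mf p$, and that the claim holds for all proper quotients of $N$. The module $H=H^1(G,B\oo N)$ is finitely generated over $B^G$, and it vanishes after localization at $\mf p$. It is therefore killed by some $u\in\Lambda\setminus\mf p$. On the other hand, the exact sequence
\[
0\to B\oo N\xrightarrow{\ u\ } B\oo N\to B\oo (N/uN)\to 0
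\]
shows that $uH=H$. So $H=0$, proving the claim.

Consequently the functor $N\mapsto (B\oo N)^G$ is exact. It commutes with direct sums, so it is isomorphic to $B^G\oo -$.
\end{proof}

The last result of this section transfers singularities from the quotient of the normal cone.

\begin{proposition}\label{prop:cone}
Assume that $H^1(L,\kk[C_x])=0$. If $C_x\git L$ is Gorenstein, then $X\git G$ is Gorenstein at $\bar x$. If $X$ is integral, then $\dim X\git G=\dim C_x\git L$.
\end{proposition}

\begin{proof}
Let $B=\kk[X]$, let $I\subset B$ be the ideal of $O$, and let $\mc R=B[t,It^{-1}]$, graded by $\deg t=-1$. By (\ref{eq:shapiro}) we have $H^1(G,\mc R/t)=0$. So $t$ acts surjectively on $H^1(G,\mc R)$. This module is Noetherian by Theorem \ref{thm:vdk}, hence $t$ also acts injectively. It follows that
\[
\mc R^G/t\mc R^G=(\mc R/t)^G=\kk[C_x]^L, \qquad \mbox{while} \qquad \mc R^G[t^{-1}]=B^G[t,t^{-1}].
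\]
The statement on dimensions is now clear. If $\kk[C_x]^L$ is Gorenstein, then $\mc R^G$ is Gorenstein at the maximal ideal $\mf M=(t,\mc R^G_{>0})$. The prime $\mc R^G\cap I^G[t,t^{-1}]$ is contained in $\mf M$. The localization of $\mc R^G$ at this prime is thus Gorenstein, and it is faithfully flat over the local ring of $B^G$ at $\bar x$.
\end{proof}

\section{Quiver case}

Let $Q$ be a quiver with vertices $1,\dots,r$, and let $\overline Q$ be its double, obtained by adding a reverse arrow $\gamma^*$ for each $\gamma\in Q$. Fix non-zero vector spaces $V_i$ of dimensions $\bn=(n_i)$, and put
\[
L=\prod_{i}\GL(V_i),\qquad \mf l=\bigoplus_i \End(V_i),\qquad W=\bigoplus_{\gamma\in \overline Q}\Hom(V_{t\gamma},V_{h\gamma}).
\]
Let $\mf l_0\subset \mf l$ be the kernel of the total trace, and $c=\dim \mf l_0=\dim L-1$. The moment map is
\[
\mu:W\to \mf l_0,\qquad \mu(\phi)=\sum_{\gamma\in Q}(\phi_\gamma\phi_{\gamma^*}-\phi_{\gamma^*}\phi_\gamma).
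\]
We study the scheme $Z=Z(Q,\bn)=\mu^{-1}(0)$ and the graded ring $A=\kk[Z]^L$. Consider the symmetric form
\[
\langle \bfm,\bfm'\rangle=\sum_{\gamma\in\overline Q}m_{t\gamma}m'_{h\gamma}-2\sum_i m_im'_i .
\]
We call $Q$ \emph{thick} if $\langle e_i,e_j\rangle\geq 2$ for all $i,j$. Equivalently, every vertex carries at least two loops, and any two distinct vertices are joined by at least two arrows. \emph{In this section $Q$ is assumed to be thick.}

The complete intersection property and the existence of simple points in the next result are special cases of \cite{CB1}. Degenerations of commutator equations by weights were used in \cite{Kn, AA}.

\begin{proposition}\label{prop:shell}
The scheme $Z$ is a normal complete intersection of codimension $c$ in $W$, and it contains a simple representation of $\overline Q$. If $\cha\kk>0$, then $Z$ is strongly $F$-regular. Moreover, $H^i(L,\kk[Z])=0$ for $i>0$.
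\end{proposition}

\begin{proof}
Choose bases of the spaces $V_v$. The ideal of $Z$ is generated by $c$ quadrics: the entries $(\mu_v)_{ij}$ with $(i,j)\neq(1,1)$, and the traces $\tr\mu_v$ with $v\geq 2$. At each vertex $v$ select two loops, so that
\[
\mu_v=xy-yx+zw-wz+\cdots,
\]
where we omit $v$ from the notation for the four matrices. For $v\geq 2$ select also an arrow $\gamma_v$ joining $v$ and $1$.

We define three weights on the variables. Let $\wt_0$ be $1$ on the entries of $x,y,w$ and on the $z_{ij}$ with $i\geq j$. Let $\wt_1$ be $1$ on the variables $(\phi_{\gamma_v})_{11}$, and further set
\[
\begin{array}{c|cccc}
 & x_{ij} & y_{ij} & z_{ij} & w_{ij}\\ \hline
\wt_1 & -j & i & 3i-2j & 2i-3j\\
\wt_2 & -2i(j-1) & 2(i-1)j-(i-1)^2 & 2ij & -2ij-i^2 .
\end{array}
\]
All unspecified weights are zero. Take a monomial order that compares the degree first, and then $\wt_0,\wt_1,\wt_2$ in turn.

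Because of $\wt_0$, the initial term of $(\mu_v)_{ij}$ comes from the four displayed products. Their terms have $\wt_1$ equal to $0$, $i-j$, $3(i-j)$ and $2(i-j)$, respectively. So $xy$ dominates if $i<j$, and $zw$ dominates if $i>j$. We also have
\[
\wt_2(x_{il}y_{lj})=(j-i)^2-(l-1-j+i)^2,\qquad \wt_2(z_{il}w_{lj})=(i-j)^2-(l-i+j)^2 .
\]
If $i=j\geq 2$, these formulas show that $x_{i1}y_{1i}$ has $\wt_2=0$, and that all other terms of the four products have $\wt_2<0$. Therefore, for $(i,j)\neq (1,1)$,
\[
\ini(\mu_v)_{ij}=\begin{cases} x_{i,j-i+1}\,y_{j-i+1,j} & \mbox{if } i\leq j,\\ z_{i,i-j}\,w_{i-j,j} & \mbox{if } i>j.\end{cases}
\]
The trace $\tr \mu_v$ involves only the arrows at $v$ that are not loops. For $v\geq 2$ its initial monomial is thus $(\phi_{\gamma_v})_{11}(\phi_{\gamma_v^*})_{11}$. The product of all these monomials is squarefree, and involves no diagonal entry $z_{ii}$.

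Let $\Delta$ be the product, over all vertices, of the discriminants of the characteristic polynomials of the matrices $z$. The $\wt_0$-initial form of such a discriminant is its restriction to lower triangular matrices, namely $\prod_{i<j}(z_{ii}-z_{jj})^2$. By Lemma \ref{lem:fedder}, $Z$ is a complete intersection, and $\Delta$ is split in positive characteristic.

We now describe the open set $\Delta\neq 0$. Let $\mf t^\circ\subset\mf l$ be the set of tuples of diagonal matrices, each with distinct entries. The conjugation map from $L\times \mf t^\circ$ to the locus in $\mf l$ where $\Delta\neq 0$ is smooth and surjective. After pulling back along it, we may assume that the matrices $z$ are diagonal. The off-diagonal equations then determine the off-diagonal entries of $w$, and the diagonal equations involve neither $z$ nor $w$. Hence the pull-back is a product $L\times\mf t^\circ\times \bb A^{\sum n_i}\times H$, with $H$ defined by the diagonal equations.

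To describe $H$, let $\Gamma$ be the oriented graph whose vertices are the chosen basis vectors. It has one edge $e$ for each matrix entry $u_e=(\phi_\gamma)_{ij}$, where $\gamma\in Q$ is not one of the loops $z$. Put $u_e^*=(\phi_{\gamma^*})_{ji}$. The equations of $H$ say that the $1$-chain $\sum_e u_eu_e^*\,[e]$ is a cycle. Any two distinct vertices of $\Gamma$ are joined by at least two edges, so each edge is avoided by some spanning tree $\Theta$. Given $\Theta$, the equations can be rewritten as
\[
u_eu_e^*=\sum_{e'\notin \Theta}\varepsilon_{ee'}\,u_{e'}u_{e'}^*\qquad (e\in\Theta),
\]
with $\varepsilon_{ee'}\in\{0,\pm1\}$. In positive characteristic, Lemma \ref{lem:fedder} shows that $u_{e'}$ is split in $\kk[H]$ for $e'\notin\Theta$. So the product of all the $u_e$ is split. Where this product is non-zero, $H$ is the product of a torus and the space of cycles. Thus $H$ is strongly $F$-regular. By faithfully flat descent so is $\kk[Z][1/\Delta]$, and hence so is $\kk[Z]$.

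In particular $Z$ is normal in every positive characteristic. It is defined over $\bb Z$, and geometric normality of fibers is a constructible condition, so $Z$ is also normal in characteristic zero.

In any characteristic $\Gamma$ has a cycle with no zero coefficient, since $\kk$ is infinite and every edge lies on a circuit. This gives a point of $Z$ with $z\in \mf t^\circ$ and with all $u_e,u_e^*$ non-zero. A subrepresentation is spanned by basis vectors, and the connectedness of $\Gamma$ forces it to be zero or everything.

The last claim is a case of \cite[Proposition 3.5]{Lo}. It also follows by applying Lemmas \ref{lem:good} and \ref{lem:wedge} to the Koszul resolution $\kk[W]\oo\bigwedge^\bullet\mf l_0^*$ of $\kk[Z]$.
\end{proof}

Put $a=2c-\dim W=-2-\langle\bn,\bn\rangle$.

\begin{lemma}\label{lem:canonical}
The ring $A$ is a normal domain of dimension $-a$, with graded canonical module $\omega_A\cong A(a)$.
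\end{lemma}

\begin{proof}
The cone $Z$ is normal and connected, so $A$ is a normal domain. Under the trace form, the annihilator in $\mf l$ of the image of $d\mu_\phi$ is $\End(\phi)$. Hence the non-empty open set $Z^s$ of simple representations is smooth. Its points have closed orbits and stabilizer $\bb G_m$. So $Z^s$ is a principal $L/\bb G_m$-bundle over a smooth open subset $U\subset \Spec A$ \cite[Proposition 0.9]{MFK}, and $\dim U=\dim W-2c=-a$.

A point outside $U$ is a direct sum of $s\geq 2$ simple representations, of dimension vectors $\bfm_1,\dots,\bfm_s$. Apply the dimension formula to each $\bfm_j$, on its support. We see that such points form a set of codimension at least
\[
2+\langle\bn,\bn\rangle-\sum_j\big(2+\langle\bfm_j,\bfm_j\rangle\big)=2-2s+2\sum_{j<l}\langle \bfm_j,\bfm_l\rangle\geq 2(s-1)^2\geq 2 .
\]
The group $L$ acts trivially on the determinants of $W$, $\mf l_0$ and $\mf l/\kk$. Adjunction gives an equivariant isomorphism $\omega_Z\cong\mc O_Z(a)$, which therefore descends to $\omega_U\cong \mc O_U(a)$. Taking sections over $U$ finishes the proof.
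\end{proof}

We now use the schemes $Z(Q,\bn)$ as local models, in the notation of the previous section.

\begin{defn}
A point $x\in X$ with closed orbit has \emph{type $(Q,\bn)$} if its stabilizer is $L=\prod_i\GL(V_i)$, and there are an $L$-isomorphism $N_x\cong W$ and an injective linear map $\Ob_x\to\mf l_0$ that carry $\kappa_x$ to the composition $T_xX\to N_x\xrightarrow{\mu}\mf l_0$.
\end{defn}

Types are recognized as follows. Suppose that a space $\bigoplus_{i,j}H_{ij}$ has a non-degenerate alternating form $\sigma$ which pairs $H_{ij}$ only with $H_{ji}$. Consider the map
\begin{equation}\label{eq:square}
\bigoplus_{i,j}H_{ij}\oo\Hom(V_i,V_j)\longrightarrow \mf l,\qquad \sum_l h_l\oo\phi_l\longmapsto\sum_{l,l'}\sigma(h_l,h_{l'})\,\phi_l\phi_{l'} .
\end{equation}
A symplectic basis compatible with the decomposition identifies it with the moment map of a quiver for which $\langle e_i,e_j\rangle=\dim H_{ij}-2\delta_{ij}$.

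\begin{lemma}\label{lem:type}
Suppose that $x$ has type $(Q,\bn)$ with $Q$ thick. Then $C_x=Z(Q,\bn)$. The ring $\mc O_{X,x}$ is a normal complete intersection of dimension $\dim T_xX-c$, and it is strongly $F$-regular if $\cha\kk>0$.
\end{lemma}

\begin{proof}
The ideal $\mf a$ has $\dim\Ob_x\leq c$ generators. Their quadratic parts span the same space as the $c$ components of $\mu$, which form a regular sequence by Proposition \ref{prop:shell}. So there are exactly $c$ generators, and their quadratic parts generate the ideal of the tangent cone. Thus the tangent cone is the preimage of $Z$ under $T_xX\to N_x$.

By homogeneity, $X$ is normally flat along the smooth orbit of $x$. The tangent cone is therefore also the preimage of $C_x$ \cite[IV, 19.7.1]{EGA}, and so $C_x=Z$.

Normality passes from the associated graded ring to the local ring. So does strong $F$-regularity in the Gorenstein case, by \cite[Corollary 4.7]{HH2} applied to the extended Rees algebra.
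\end{proof}

The next lemma is the infinitesimal part of Crawley-Boevey's local description of quiver varieties \cite[Section 4]{CB2}. It needs no slice theorem.

\begin{lemma}\label{lem:localquiver}
Every point $x\in Z$ with closed orbit has type $(Q',\bn')$ for some thick quiver $Q'$.
\end{lemma}

\begin{proof}
The representation $x$ is semisimple. Write it as $\bigoplus_j E_j\oo V_j'$, with the $E_j$ simple and distinct, of dimension vectors $\bfm_j$. Its stabilizer is $L'=\prod_j\GL(V'_j)$. The space $N_x$ is the middle cohomology of the complex $\mf l\to W\to\mf l$ given by the action and by $d\mu_x$. This complex decomposes as $\bigoplus_{i,j} \mc K_{ij}\oo \Hom(V_i',V_j')$, where $H^0(\mc K_{ij})=\Hom(E_i,E_j)$. The trace form and the alternating form
\[
\sigma(h,h')=\sum_{\gamma\in Q}\tr(h_\gamma h'_{\gamma^*}-h_{\gamma^*}h'_\gamma)
\]
make $\mc K_{ij}$ dual to $\mc K_{ji}$. So $\sigma$ induces perfect pairings between the spaces $H_{ij}=H^1(\mc K_{ij})$ and $H_{ji}$. Taking Euler characteristics, $\dim H_{ij}-2\delta_{ij}=\langle \bfm_i,\bfm_j\rangle\geq 2$.

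The equations of $Z$ give an obstruction theory with values in $\mf l_0/d\mu_x(W)=(\mf l'/\kk)^*$, and we identify this space with $\mf l'_0$ by the trace form of $\mf l'$. As $\mu(x+v)=d\mu_x(v)+\mu(v)$, the obstruction to extending a tangent vector $v$ is the class of $\mu(v)$. Pairing with elements of $\mf l'$ shows that this class is given by (\ref{eq:square}).
\end{proof}

Induction on $\dim L$ will now take care of all points of $\Spec A$ outside the image of the fixed space $W^L$. This space need not split off from $W$ when the characteristic divides some $n_i$, so we cut it down instead. Let $f_1,\dots,f_s\in A$ be the determinants of the $\phi_\gamma$, where $\gamma$ runs over the loops of $\overline Q$. Their only common zero in $W^L$ is the origin. Let $K$ be their Koszul complex over $A$, let $\mf m=A_{>0}$, and put
\[
\delta=\sum_j\deg f_j,\qquad b=a+\delta .
\]
The weight argument below is of the kind used by Van den Bergh for trace rings \cite{VdB}, and in the quantization theorem of Teleman \cite{Te} and Halpern-Leistner \cite{HLe}. These references work in characteristic zero, so we give the details.

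\begin{proposition}\label{prop:window}
Assume that $\dim L>1$. Then $b<0$, and $H^i_{\mf m}(K)_m=0$ for all $i$ and all $m\geq b/2$.
\end{proposition}

\begin{proof}
Let $F=\mf l_0^*\oplus\bigoplus_j\kk f_j$, a graded $L$-module with $\mf l_0^*$ in degree two. Let $\mc K=\mc O_W\oo\bigwedge^\bullet F$ be the Koszul complex of $\mu$ and the $f_j$. By Proposition \ref{prop:shell} it is quasi-isomorphic to $K\oo_A\kk[Z]$, and the localizations of $\kk[Z]$ at invariants have no higher cohomology. Let $\mathrm{Null}\subset W$ be the nullcone. Using the \v{C}ech complex on homogeneous generators of $\kk[W]^L$, we obtain
\begin{equation}\label{eq:null}
R\Gamma_{\mf m}(K)=R\Gamma\big(L,\,R\Gamma_{\mathrm{Null}}(W,\mc K)\big).
\end{equation}

\emph{Step 1: the strata.}
We use the Hesselink stratification of the nullcone, which exists in every characteristic (\cite[Section 4]{He}, \cite[Sections 12, 13]{Ki}; see also \cite[Section 2]{CP}). Its finitely many strata are stable under $L$ and scaling. They can be ordered so that each stratum $\Sigma$ is closed in the open complement $W'$ of the preceding ones. To $\Sigma$ belong a cocharacter $\lambda$ of $L$, with parabolic subgroup $P$ and weight spaces $W_\alpha$, and an integer $k>0$, with the following properties. The set $Y=W_{\geq k}\cap W'$ is the preimage of an open subset $Y_0\subset W_k$ under the projection $W_{\geq k}\to W_k$, and the proper map
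\[
\pi: L\times^PY\to W'
\]
is injective with image $\Sigma$. For the stratum $\{0\}$ we take $\lambda=0$ and $k=1$.

We check that $\pi$ is also unramified. Otherwise there are $v\in Y$ and $\xi\in\mf l\setminus\operatorname{Lie}P$ with $\xi\cdot v\in W_{\geq k}$. Let $\xi'$ be the component of $\xi$ of lowest $\lambda$-weight, which is negative, and let $v_0\in Y_0$ be the projection of $v$. Then $\xi'\cdot v_0=0$, so $\xi'$ is a nilpotent endomorphism of the representation $v_0$. Hence $1+\xi'$ fixes $v_0$ and does not lie in $P$. This contradicts injectivity.

So $\pi$ is a closed immersion and $\Sigma$ is smooth. Along $Y$, its normal bundle $\mc N$ fits into an exact sequence
\begin{equation}\label{eq:normal}
0\to(\mf l/\operatorname{Lie}P)\oo\mc O_Y\to (W/W_{\geq k})\oo\mc O_Y\to\mc N\to 0 .
\end{equation}
The local cohomology sheaf of $\mc O_{W'}$ along $\Sigma$ has an exhaustive filtration with quotients $\det\mc N\oo(\Sym^l\mc N^*)^*$, $l\geq 0$. By (\ref{eq:null}), it is enough to show for each stratum that $R\Gamma(P,R\Gamma(Y,\mc F_{l,j}))$ vanishes in degree $m$, where
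\[
\mc F_{l,j}=\det\mc N\oo(\Sym^l\mc N^*)^*\oo\textstyle\bigwedge^jF .
\]

\emph{Step 2: weights.}
A $P$-module whose $\lambda$-weights are all negative has no cohomology. Indeed, the functions on the unipotent radical of $P$ have non-positive $\lambda$-weights, and $\lambda$ is central in a Levi subgroup. Define the \emph{total weight} of an element of degree $m$ and $\lambda$-weight $u$ to be $u+km$. This is the weight for the cocharacter $t\mapsto t^{-k}\lambda(t)$, which fixes $Y_0$. It suffices to show that all total weights in $H^*(Y,\mc F_{l,j})$ are less than $km$.

The coordinates along the fibers of $Y\to Y_0$ have negative total weight. So the total weights in $H^*(Y,\mc F_{l,j})$ are bounded above by the largest total weight of $\mc F_{l,j}|_{Y_0}$. Let $\alpha$ and $\beta$ run over the $\lambda$-weights of $W$ and of $\mf l$, with multiplicities, and write $u_+=\max(u,0)$. By (\ref{eq:normal}), the total weights of $\mc N|_{Y_0}$ are negative, and those of $\mc F_{l,j}|_{Y_0}$ are at most
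\begin{equation}\label{eq:bound}
-\sum_\alpha(k-\alpha)_+ +\sum_\beta(-\beta)_+ +\Big(\sum_\beta(2k-\beta)_+-2k+k\delta\Big).
\end{equation}
The first two sums come from $\det\mc N$, and the bracket is the sum of the positive total weights of $F$. Both multisets of weights are symmetric about zero, and $(u-\alpha)_++(u+\alpha)_+=u+\max(u,|\alpha|)$ for $u\geq0$. Therefore (\ref{eq:bound}) equals $(kb-\Xi)/2$, where
\[
\Xi=\sum_\alpha\max(k,|\alpha|)-\sum_\beta\big(|\beta|+\max(2k,|\beta|)\big)+2k-k\delta .
\]
The stratum thus contributes nothing in degrees $m\geq b/2$, provided that $\Xi>0$. For the stratum $\{0\}$ we have $\Xi=-b$, so the inequality $b<0$ is a case of $\Xi>0$.

\emph{Step 3: the estimate.}
Let $g_i\geq2$ be the number of loops of $Q$ at $i$. Then $W$ contains $2g_i$ copies of $\End(V_i)$, and $\delta=\sum_i 2g_in_i$. For a weight $\beta$ of $\End(V_i)$ we have
\[
2g_i\max(k,|\beta|)-|\beta|-\max(2k,|\beta|)\geq(2g_i-3)k .
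\]
For the $n_i$ zero weights on the diagonal, the left side equals $(2g_i-2)k$. The arrows of $\overline Q$ that are not loops provide at least $2r(r-1)$ further weights $\alpha$. Adding up,
\[
\Xi/k\ \geq\ 2+2r(r-1)+\sum_{i=1}^r\big(n_i(n_i-3)+2(g_i-2)n_i(n_i-1)\big).
\]
Each term of the last sum is at least $-2$. So $\Xi/k\geq 2(r-1)^2>0$ if $r\geq2$. If $r=1$, then $n_1\geq 2$ and the bound is $(n_1-1)(n_1-2)+2(g_1-2)n_1(n_1-1)$. This is positive unless $n_1=g_1=2$.

\emph{Step 4: the case $r=1$, $n_1=g_1=2$.}
Here $a=-10$, $\delta=8$ and $b=-2$, so $\Xi>0$ for the stratum $\{0\}$. There is one other stratum. It has $\lambda(t)=\operatorname{diag}(t,t^{-1})$ and $k=2$, and $Y=\bb A^4\setminus\{0\}$ consists of the non-zero quadruples of strictly upper triangular matrices. One finds $\Xi=0$. All seven total weights of $F$ are positive, so the bound (\ref{eq:bound}) is attained only by $\mc F_{0,7}$. It remains to treat this line bundle in degree $m=-1$.

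By (\ref{eq:normal}), $\det\mc N$ is free on a generator of degree $-12$, while $\bigwedge^7F$ has degree $14$. The cohomology of $\mc O_Y$ lives in degrees $\geq0$ and $\leq-4$. So the cohomology of $\mc F_{0,7}$ lives in degrees $\geq2$ and $\leq-2$, and it vanishes in degree $-1$.
\end{proof}

\begin{theorem}\label{thm:quiver}
For a thick quiver $Q$ and any $\bn$, the variety $Z(Q,\bn)\git L$ is normal and Gorenstein, of dimension $2+\langle\bn,\bn\rangle$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:canonical}, only the Gorenstein property is in question. We use induction on $\dim L$, for all thick quivers at once. If $\dim L=1$, then $A$ is a polynomial ring.

Let $\dim L>1$. A closed orbit outside $W^L$ has a stabilizer of smaller dimension. By Lemmas \ref{lem:localquiver} and \ref{lem:type}, Propositions \ref{prop:shell} and \ref{prop:cone}, and the induction hypothesis, $A$ is Gorenstein away from the image of $W^L$.

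Let $\omega^\bullet$ be the graded dualizing complex of $A$, normalized so that $R\Gamma_{\mf m}(\omega^\bullet)$ is the graded dual $A^*$. Its lowest cohomology module is $\omega_A\cong A(a)$. Hence there is a triangle
\[
A[\dim A]\longrightarrow\omega^\bullet(-a)\longrightarrow D\longrightarrow
\]
in which $D$ is supported on the locus where $A$ is not Cohen--Macaulay. This locus lies in the image of $W^L$, so the cohomology of $K\oo D$ has finite length. We show that it vanishes in each degree $m$.

Suppose that $m\leq b/2$. Then $m<0$, so $K_m=0$. The complex $\Hom_A(K,A)$ is a shift of $K(\delta)$. By local duality, the cohomology of $(K\oo\omega^\bullet(-a))_m$ is therefore dual to $H^*_{\mf m}(K)_{b-m}$. This vanishes by Proposition \ref{prop:window}, since $b-m\geq b/2$.

Suppose that $m\geq b/2$. Since $K\oo D=R\Gamma_{\mf m}(K\oo D)$, we may tensor the triangle with $K$ and then apply $R\Gamma_{\mf m}$. The first term vanishes in degree $m$ by Proposition \ref{prop:window}. The second term is $K\oo A^*(-a)$. It lives in degrees at most $\delta+a=b$, and $b<m$.

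Thus $K\oo D=0$, and $D=0$ by Nakayama's lemma. So $\omega^\bullet$ is a shift of $A(a)$, which means that $A$ is Gorenstein.
\end{proof}

Theorem \ref{thm:comm} is the case of the quiver with one vertex and $g$ loops.

\section{Surface case}\label{sec:surfaces}

We recall how the moduli spaces are constructed (\cite{La1}, \cite[Section 1]{La3}). There is a $T$-scheme $R$ of finite type with an action of $G=\GL_N$ such that $\mc M=[R/G]$. There is also an affine invariant morphism $R\to M$, which over affine open subsets has the form $\Spec B\to\Spec B^G$. After a base change $T'\to T$, the moduli space is the quotient of $R_{T'}$ in the same sense.

A point $x$ with closed orbit in a geometric fiber $R_\kk$ corresponds to a polystable sheaf
\[
E=\bigoplus_{i=1}^rE_i\oo V_i,
\]
with the $E_i$ stable and distinct. Every orbit closure contains a closed orbit, so an open $G$-invariant condition on $R_\kk$ can be tested at these points. We use the following facts from deformation theory.

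\begin{enumerate}
\item[(D1)] The stabilizer of $x$ is $L=\prod_i\GL(V_i)$, and $N_x=\Ext^1(E,E)$. As $L$-modules,
\[
\Ext^q(E,E)=\bigoplus_{i,j}\Ext^q(E_i,E_j)\oo\Hom(V_i,V_j).
\]
\item[(D2)] The morphism $R\to T$ has an obstruction theory at $x$ with values in $\Ext^2(E,E)_0$, compatible with automorphisms of $E$. On the fiber, the obstruction to extending a tangent vector with class $v\in\Ext^1(E,E)$ to second order is the Yoneda square $v^2$, up to sign.
\end{enumerate}

With $\Ext^2(E,E)$ in place of $\Ext^2(E,E)_0$ this is standard, as $R\to\mc M$ is smooth (see \cite[Section 2.A]{HL}). The Yoneda square arises from the equation $(\partial+v)^2=0$ for deforming the differential of a locally free resolution, so no division by $2$ is involved. Over an arbitrary base, the trace of the obstruction is the obstruction to deforming the determinant \cite{LO}. The latter vanishes because $\Pi$ is smooth over $T$.

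\begin{proof}[Proof of Theorem \ref{thm:surfaces}]
(1) Let $x\in R_\kk$ be as above, lying over $t\in T$. Choose a complete Noetherian local ring $\Lambda$ with residue field $\kk$ that is flat and local over $\mc O_{T,t}$ \cite[$0_{\rm III}$, 10.3.1]{EGA}. By (D2), the completed local ring of $R_\Lambda$ at $x$ has a presentation (\ref{eq:pres}), with $m=\dim T_xR_\kk$ and $e\leq\dim\Ext^2(E,E)_0$. By (D1) and (\ref{eq:expdim}),
\[
\dim_xR_\kk=m-\dim\Ext^2(E,E)_0 .
\]
Hence $e=\dim\Ext^2(E,E)_0$, and the relations reduce to a regular sequence in $\kk[[y_1,\dots,y_m]]$. It follows that $R_\Lambda$ is flat over $\Lambda$ at $x$, with a complete intersection fiber \cite[Corollary to Theorem 22.5]{Ma}. This condition is open and $G$-invariant, and it descends along the flat base change. So it holds everywhere on $R$.

We also see that $\dim\Ob_x=e$. The injection $\Ob_x\to\Ext^2(E,E)_0$ is therefore an isomorphism, and it is $L$-equivariant by its uniqueness. By (D1) and Lemma \ref{lem:good}, both $N_x$ and $\Ob_x$ are good. Proposition \ref{prop:acyclic}, applied at every closed orbit, shows that $H^1(G,B\oo\kk)=0$ for each affine piece $\Spec B$ of $R$ as above and each geometric point of $T$. Proposition \ref{prop:bc} now gives flatness and base change.

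(2) Trivialize the canonical bundle of the fiber $S_\kk$. By Serre duality, $\Ext^2(E_i,E_j)=0$ for $i\neq j$, and the trace identifies $\Ext^2(E_i,E_i)$ with $\kk$. Thus $\Ext^2(E,E)=\mf l$ and $\Ext^2(E,E)_0=\mf l_0$. Put $H_{ij}=\Ext^1(E_i,E_j)$ and $\sigma(h,h')=\tr(hh')$. The form $\sigma$ is non-degenerate, and the Yoneda square is the map (\ref{eq:square}).

The form $\sigma$ is alternating, in characteristic two as well. To see this, choose a splitting $V_i=\kk\oplus V_i'$ for each $i$. It allows us to view any $h\in\bigoplus H_{ij}$ as an element of $\Ext^1(E,E)$, and then $\sigma(h,h)=\tr(h^2)=0$ by (D2).

Since $\dim H_{ij}-2\delta_{ij}=-\chi(E_i,E_j)\geq2$, the point $x$ has type $(Q,\bn)$ for a thick quiver $Q$, and $\langle\bn,\bn\rangle=-\chi(E,E)$. By Lemma \ref{lem:type}, the scheme $R_\kk$ is normal and $\mc M$ has the expected dimension. By part (1), the fiber of $M$ is $R_\kk\git G$, so it is normal. By Lemma \ref{lem:type}, Propositions \ref{prop:shell} and \ref{prop:cone}, and Theorem \ref{thm:quiver}, it is Gorenstein of dimension $2-\chi(E,E)$ at $E$.
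\end{proof}

\begin{remark}
Lemma \ref{lem:type} also shows that, in the situation of part (2), the schemes $R_\kk$ are strongly $F$-regular in positive characteristic. The same holds in the situation of Theorem \ref{thm:curves}, by the proof below. We make no such claim for the quotients. We also leave open whether base change holds when the dimension exceeds the expected one.
\end{remark}

\section{Curve case}

Let $C\to T$ and $\tau$ be as in the introduction. The space $M(C/T,\tau)$ is a quotient $R\git G$ of the kind described in Section \ref{sec:surfaces} \cite[Theorem 1.1]{La3}. So our task is to supply the deformation theory. For two $\tau$-connections $E,E'$ on a geometric fiber $C_\kk$, put
\[
\Ext^q(E,E')=\bb H^q\big(C_\kk,\ \mc Hom(E,E')\xrightarrow{\ \nabla\ }\mc Hom(E,E')\oo\omega\big).
\]
Then $\Ext^0(E,E')$ is the space of morphisms of $\tau$-connections. Composition defines products. Exact forms have no residues, so there is a trace map $\Ext^2(E,E)\to H^1(C_\kk,\omega)=\kk$. By Serre duality and the five lemma, it gives perfect pairings between $\Ext^q(E,E')$ and $\Ext^{2-q}(E',E)$. By Riemann--Roch, for non-zero $E$ and $E'$,
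\begin{equation}\label{eq:euler}
\chi(E,E')=-(2g-2)\rank E\,\rank E'\leq-2 .
\end{equation}

\begin{lemma}\label{lem:defo}
With these definitions, \textup{(D1)} and \textup{(D2)} hold for $\tau$-connections.
\end{lemma}

\begin{proof}
We follow the usual \v{C}ech description (cf.\ \cite{Ni}). Cover $C_\kk$ by two affine open sets $U_0,U_1$. A deformation of $(E,\nabla)$ over a local Artinian $\kk$-algebra consists of $\tau$-connections $\nabla+\theta_i$ on the $U_i$ and a gluing map $1+u$ on $U_0\cap U_1$, subject to
\[
\nabla(u)+\theta_0-\theta_1+(\theta_0u-u\theta_1)=0 .
\]
The linear part is the cocycle condition for $\Ext^1(E,E)$, and the quadratic part is the square of $(u,\theta_0,\theta_1)$, up to sign. Together with Schur's lemma for stable objects, this gives (D1) and the last assertion of (D2).

Now let $A'\to A$ be a small extension of local Artinian rings over $T$, with kernel $\mf i$, and take a deformation over $A$. Lift its underlying bundle to a bundle $E'$ on $C_{A'}$, and lift the $\tau$-connection to $\nabla_i'$ on $U_i$. The difference $\nabla'_0-\nabla'_1$ defines a class in
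\[
\Ext^2(E,E)\oo\mf i=\coker\big(H^1(\mc End\,E)\to H^1(\mc End\,E\oo\omega)\big)\oo\mf i .
\]
This class is independent of the choices, and it vanishes exactly when the deformation lifts. Its trace is the difference of the induced $\tau$-connections on $\det E'$. Up to sign, this represents $\tau\cdot c_1(\det E')=\tau\cdot d$ in $H^1(C_{A'},\omega)=A'$, which is zero by (\ref{eq:taud}). So the obstruction lies in $\Ext^2(E,E)_0\oo\mf i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
Besides the presentation as a quotient, the proof of Theorem \ref{thm:surfaces} uses only (D1), (D2), the perfect trace pairings, and the inequalities $\chi(E_i,E_j)\leq-2$. We have verified all of these, so the same proof applies. By (\ref{eq:euler}), the dimension is $2-\chi(E,E)=2n^2(g-1)+2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hitchin}]
By Theorem \ref{thm:curves} and the fiberwise criterion for flatness, we may assume that $T=\Spec\kk$. Put $\nu(n)=n^2(g-1)+1$. The Hitchin morphism
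\[
h:M_{\rm Dol}\longrightarrow\bigoplus_{i=1}^nH^0(C,\omega^{\oo i})
\]
is proper \cite{Ni}. Its target has dimension $\nu(n)$, and its source is Cohen--Macaulay of pure dimension $2\nu(n)$.

We claim that the nilpotent locus $h^{-1}(0)$ has dimension at most $\nu(n)$. This goes back to Laumon \cite{Lau}, and we recall an argument that is valid in every characteristic. The stable locus is smooth, with tangent spaces $\Ext^1(E,E)$. Let $\Sigma$ be a reduced irreducible component of its nilpotent part. After shrinking $\Sigma$ and passing to an \'etale cover, we may assume that it is smooth and carries a universal family. We may also assume that the kernels of the powers of the Higgs field form a flag of subbundles.

Let $\mf p\subset\mc End\,E$ be the subsheaf preserving this flag, and let $\mf u\subset\mf p$ be the subsheaf acting by zero on its graded pieces. Tangent vectors to $\Sigma$ come from $\bb H^1(\mf p\to\mf u\oo\omega)$. Since $\tr(\mf p\cdot\mf u)=0$, they form an isotropic subspace for the trace pairing. Hence $\dim\Sigma\leq\nu(n)$. Any point of $h^{-1}(0)$ is a direct sum of stable nilpotent Higgs bundles of slope $d/n$, whose ranks $n_j$ add up to $n$. The claim follows because $\sum_j\nu(n_j)\leq\nu(n)$.

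The morphism $h$ is equivariant for an action of $\bb G_m$ that contracts the target to the origin. By properness and semicontinuity, all its fibers have dimension at most $\nu(n)$. Therefore $h$ is flat \cite[Theorem 23.1]{Ma}.

Finally, let $\cha\kk=p>0$ divide $d$, and let $C'$ be the Frobenius twist of $C$. The Hodge--Hitchin morphism
\[
M_{\rm Hod}\longrightarrow\bb A^1\times\bigoplus_{i=1}^nH^0(C',\omega_{C'}^{\oo i})
\]
is proper, and it is $\bb G_m$-equivariant with positive weights on the target. Its fiber over the origin is $h^{-1}(0)$ as a set (see \cite[Section 2.2]{dCZ1} for these facts). By Theorem \ref{thm:curves}, $M_{\rm Hod}$ is flat over $\bb A^1$ with Gorenstein fibers. It is thus Cohen--Macaulay of pure dimension $2\nu(n)+1$, and the same argument proves flatness. Restricting to $\tau=1$ gives the statement for $M_{\rm dR}$.
\end{proof}

\end{document}
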